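\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{claim}{Claim}
\newtheorem*{definition}{Definition}
\newcommand{\Cay}{\mathrm{Cay}}
\newcommand{\Reach}{\mathrm{Reach}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\title{Rainbow cycles in directed graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Erd\H os and Heilbronn asked how large a subset of a group must be before some product of distinct elements is the identity. In the Cayley graph, this asks for a rainbow directed cycle. We solve the corresponding problem for arbitrary edge-colored directed graphs asymptotically, with no assumption on in-degrees. If every vertex of an $n$-vertex directed graph sends out edges of $(\sqrt2+o(1))\sqrt n$ different colors, then there is a rainbow cycle. More generally, $d$ colors at every vertex force a rainbow cycle of length at most $\ell\le d$ as soon as $n\le(1-o(1))(\ell d-\ell^2/2)$, where $o(1)\to0$ as $\ell\to\infty$. Both bounds are asymptotically sharp. The same argument shows that the rainbow cycle number $R(s)$ from fair division is $(1+o(1))s$.

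In the uncolored case we go further and prove the Caccetta--H\"aggkvist conjecture up to an additive error of one whenever $n/d$ is large: minimum out-degree $d$ forces a cycle of length at most $\lceil n/d\rceil+1$. The previous error term was $73$.
\end{abstract}

\section{Introduction}
Take a subset $S$ of a finite group $\Gamma$, list some of its elements without repetition, and form the partial products. Two classical problems concern such lists. The first, posed by Graham for $\mathbb F_p$, is to use all of $S$ while keeping the partial products distinct. Wilson \cite{Wi} showed that all but $o(|S|)$ elements can be used. Following work in \cite{BFMPY,BBKMM,PS}, Kuang and Wang \cite{KW} have now solved the problem for all large sets of non-identity elements.

\medskip

The second problem is to make the product return to the identity. Erd\H os and Heilbronn \cite{EH} conjectured that this is possible in an abelian group of order $n$ once $|S|\ge C\sqrt n$. Szemer\'edi \cite{Sz} proved this, and Olson \cite{Ol} obtained the bound $3\sqrt n$ in all groups. For abelian groups, Hamidoune and Z\'emor \cite{HZ} reached the asymptotically optimal bound $(\sqrt2+o(1))\sqrt n$. Our methods give the following statement, which also controls the number of factors.

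\begin{theorem}\label{group}
There is an absolute constant $C_0$ with the following property. Let $\Gamma$ be a finite group, let $S\subseteq\Gamma\setminus\{e\}$ have size $d$, and let $1\le\ell\le d$. If $|\Gamma|\le\ell d-\ell^2/2-C_0\ell^{15/16}d$, then there are distinct $s_1,\dots,s_j\in S$ with $1\le j\le\ell$ whose partial products are distinct and whose full product is $e$.
\end{theorem}

Both problems can be read in the Cayley graph $\Cay(\Gamma,S)$, in which the edge $(g,gs)$ has color $s$. The first asks for a long rainbow path and the second for a rainbow cycle. Buci\'c, Frederickson, M\"uyesser, Pokrovskiy and Yepremyan \cite{BFMPY} asked whether the group structure matters for paths. Wilson \cite{Wi} showed that asymptotically it does not: every properly colored $d$-regular directed graph has a rainbow path of length $d-o(d)$. His proof relies on a bound for the in-degrees, and he asked what can be done from out-degrees alone.

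\medskip

We take up these questions for cycles. In properly colored undirected graphs, the average degree that forces a rainbow cycle is between $\Omega(\log n)$ and $O(\log n\log\log n)$ \cite{KMSV,ABSZZ}. Directed graphs behave very differently. If $n=\ell d-\binom\ell2+1$, then $\Cay(\Z_n,\{1,\dots,d\})$ has no rainbow cycle of length at most $\ell$. We prove that this example is asymptotically extremal. The \emph{color out-degree} of a vertex is the number of different colors on the edges leaving it.

\begin{theorem}\label{main}
Let $1\le\ell\le d$, and let $G$ be an edge-colored directed graph on $n$ vertices in which every color out-degree is at least $d$. If $G$ has no rainbow cycle of length at most $\ell$, then
\[
n>\ell d-\ell^2/2-C_0\ell^{15/16}d .
\]
In particular, minimum color out-degree $\sqrt{2n}+O(n^{15/32})$ forces a rainbow cycle.
\end{theorem}

The coloring need not be proper. This lets us treat a problem of Chaudhury, Garg, Mehlhorn, Mehta and Misra \cite{CGMMM}, which arose in the study of envy-free allocations. Their \emph{rainbow cycle number} $R(s)$ is the largest $q$ for which there is a $q$-partite directed graph with the following properties: the parts are nonempty and have size at most $s$, every vertex has an in-neighbor in every other part, and no cycle visits each part at most once. They proved $s\le R(s)\le s^4+s$. The upper bound was improved to $s^{2+o(1)}$ in \cite{BBK}, to $O(s\log s)$ in \cite{AACGMM,JSSS}, and recently to $es$ by Sivashankar \cite{Si}. We show that the lower bound is asymptotically correct.

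\begin{theorem}\label{efx}
$R(s)\le s+O(s^{31/32})$.
\end{theorem}

When all edges have different colors, Theorem \ref{main} concerns short cycles in directed graphs of minimum out-degree $d$. Here Caccetta and H\"aggkvist \cite{CH} conjectured in 1978 that there is always a cycle of length at most $\lceil n/d\rceil$. Shen \cite{Sh1} proved this for $d\le\sqrt{n/2}$. For general $d$, Chv\'atal and Szemer\'edi \cite{CS} proved the bound $n/d+2500$, which Nishimura \cite{Ni} improved to $n/d+304$ and Shen \cite{Sh2} to $n/d+73$. A separate argument brings us within one of the conjecture for all large values of $n/d$.

\begin{theorem}\label{ch}
There is an absolute constant $m_0$ such that every directed graph with minimum out-degree at least $d\ge1$ and $n\ge m_0d$ vertices has a cycle of length at most $\lceil n/d\rceil+1$.
\end{theorem}

\section{Notation and Terminology}
Directed graphs are finite and have no loops and no parallel edges, but cycles of length two are allowed. Walks and cycles are directed, and $N^+(u)$ is the out-neighborhood of $u$. A walk is \emph{rainbow} if its edges have different colors. A closed walk of positive length contains a cycle. So if there is no rainbow cycle of length at most $\ell$, there is no rainbow closed walk of length between $1$ and $\ell$.

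\medskip

A colored directed graph is \emph{$d$-tidy} if every vertex has exactly $d$ out-edges and these have different colors. Any graph of minimum color out-degree at least $d$ has a spanning $d$-tidy subgraph. In a tidy graph, $C(u)$ is the set of colors leaving $u$, and $uc$ is the head of the edge of color $c$ leaving $u$. We write $\Reach_\ell(v)$ for the set of endpoints of rainbow walks of length at most $\ell$ that start at $v$.

\medskip

Logarithms are natural. The notation $\alpha\ll\beta$ means that $\alpha$ is chosen small enough in terms of $\beta$.

\section{Proof Overview}
Theorems \ref{group}, \ref{main} and \ref{efx} follow from one statement. Informally, if there are no short rainbow cycles, then we can walk for about $\ell$ steps so that the out-neighbors seen along unused colors are almost all different.

\begin{theorem}\label{key}
There is $\eta_0>0$ such that the following holds for $0<\eta\le\eta_0$, $\Lambda\ge3$ and $d\ge\ell\ge\eta^{-15}\log^2\Lambda$. Let $G$ be $d$-tidy with no rainbow cycle of length at most $\ell$, and let $v$ be a vertex with $|\Reach_\ell(v)|\le\Lambda$. Then there are vertices $u_1,\dots,u_r$ and color sets $F_1\subseteq\dots\subseteq F_r$ such that
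\begin{enumerate}
\item[\textbf{A1}] $(1-2\eta)\ell\le r\le\ell$, and $|F_j|\le j+\eta\ell$ for all $j$.
\item[\textbf{A2}] After discarding at most $10\eta\ell d$ of the pairs $(j,c)$ with $c\in C(u_j)\setminus F_j$, the remaining pairs give pairwise different vertices $u_jc$, all in $\Reach_\ell(v)$.
\end{enumerate}
\end{theorem}

In an acyclic graph this is easy: fix a topological order and always move to the last available out-neighbor. Our graph may have many cycles that are not rainbow, so we imitate this rule with a random walk, built in short segments. Until the end of Section \ref{proofs}.1 we fix the data of Theorem \ref{key} and put
\[
h=\lceil\eta^{-2}\log(\Lambda+1)\rceil,\qquad k=\lceil\eta d\rceil .
\]
Since $h\le2\eta^{-2}\log\Lambda$, we have
\begin{equation}\label{size}
h^2\le4\eta^{11}\ell\le4\eta^{11}d .
\end{equation}

\begin{definition}
A \emph{pool} is a set $P$ of colors with $|C(u)\cap P|\ge k$ for all vertices $u$. We write $N_P(u)=\{uc:c\in C(u)\cap P\}$. A \emph{strategy} for $P$ is a choice of sets $T_i(u)\subseteq C(u)\cap P$ of size $k$, one for each vertex $u$ and each $1\le i\le h$.
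\end{definition}

\begin{definition}
Given a pool, a strategy and a vertex $X_0$, a \emph{segment} consists of $h$ rounds. In round $i$ we toss independent coins $\tau_i,\beta_i\in\{0,1\}$, each equal to $1$ with probability $\eta$. We pick a color $c_i$ uniformly from $T_i(X_{i-1})$ if $\tau_i=0$, and uniformly from $C(X_{i-1})\cap P$ if $\tau_i=1$. If $\beta_i=0$ we \emph{move} to $X_i=X_{i-1}c_i$, and otherwise we \emph{pause} and set $X_i=X_{i-1}$.

The \emph{record} of the segment is the sequence of triples $(\tau_i,\beta_i,c_i)$, and $U=\{c_1,\dots,c_h\}$. The segment is \emph{void} if $|U|<h$.
\end{definition}

Whatever happened earlier, any given color is picked in round $i$ with probability at most $1/k$. By \eqref{size}, a segment is therefore void with probability at most $h^2/k\le\eta$. The first lemma stops the walk from seeing many vertices twice within one segment.

\begin{lemma}\label{short}
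Every pool has a strategy with the following property. For every $X_0$ and every $i$, the random variable that equals
\[
\Bigl|N_P(X_{i-1})\cap\bigcup_{i\le j<h}N^+(X_j)\Bigr|
\]
if $\tau_i=\beta_i=0$ and the segment is not void, and equals $0$ otherwise, has expectation at most $3\eta d$.
\end{lemma}

The second lemma says that most vertices seen during a segment have their own route to the end of the segment, using colors that the walk will avoid from then on. Seeing such a vertex again later would close a rainbow cycle.

\begin{lemma}\label{attach}
Fix a pool $P$, a strategy and a vertex $X_0$. Suppose that the rainbow walks from $X_0$ of length at most $h$ with colors in $P$ have at most $\Lambda$ different endpoints. Run a segment, and then form $Q\subseteq P\setminus U$ by including each color independently with probability $\eta$. Call $w$ \emph{attached} if there is a rainbow walk of length less than $h$ from $w$ to $X_h$ with colors in $U\cup Q$. Then the expected number of pairs $(i,w)$ such that $\tau_i=0$, $w\in N_P(X_{i-1})$ and $w$ is not attached is at most $3\eta dh$.
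\end{lemma}

The proof of Lemma \ref{attach} borrows the entropy argument of Kaimanovich and Vershik \cite{KV}, by which a random walk of slow growth forgets its individual steps. Setting aside random colors for connecting paths is standard, and is used in \cite{BFMPY,Wi}. We prove the two lemmas in Sections \ref{sec:short} and \ref{sec:attach} and combine them in Section \ref{proofs}. Section \ref{sec:ch}, which can be read on its own, proves Theorem \ref{ch}.

\section{Finding a Strategy}\label{sec:short}
\begin{proof}[Proof of Lemma \ref{short}]
We choose the sets $T_i(u)$ for $i=h,h-1,\dots,1$ in turn. Once the later sets are fixed, we can run rounds $i+1,\dots,h$ from any starting vertex $X_i=w$. Call this a \emph{tail} from $w$. Its \emph{shadow} $\Sh(w)$ is $\bigcup_{i\le j<h}N^+(X_j)$ if the colors picked by the tail are different, and is empty otherwise.

\begin{claim}
Every nonempty set $A$ of at most $d$ vertices contains a vertex $w$ with $\E|\Sh(w)\cap A|\le\eta d$.
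\end{claim}

Given the claim, apply it to $N_P(u)$, remove the vertex found, and repeat until $k$ vertices have been found. Let $T_i(u)$ consist of the colors of the edges from $u$ to these vertices. Each such vertex $w$ satisfies $\E|\Sh(w)\cap N_P(u)|\le\eta d+k\le3\eta d$, and the lemma follows by conditioning on the first $i$ rounds.

\medskip

\textit{Proof of the claim.} Suppose that it fails for $A$. Then $|A|>\eta d$, and for each $w\in A$ the event $|\Sh(w)\cap A|\ge\eta d/2$ has probability at least $\eta/2$. Put $M=\lceil\eta^{-2}\rceil$. Independently for $a=1,\dots,M$, choose $w_a$ uniformly from $A$, and then choose a tail from $w_a$ conditioned on this event. Let $Z_a$ be its shadow and $U_a$ the set of colors it picks. Given $w_a$, any fixed color lies in $U_a$ with probability at most $2h/(\eta k)$.

For $z\in Z_a$, follow the moves of the tail up to the first in-neighbor of $z$, and then take the edge to $z$. This is a walk $W_a(z)$ from $w_a$ to $z$ of length between $1$ and $h$. Let $\lambda_a(z)$ be its last color. Since $G$ is tidy, $\lambda_a$ takes each value at most $h$ times.

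Define a directed graph on $\{1,\dots,M\}$ by joining $a$ to $b\ne a$ if $w_b\in Z_a$. Given the $a$th tail, these events are independent and each has probability at least $\eta/2$. So the probability that some vertex has out-degree less than $2$ is at most $M^2(1-\eta/2)^{M-2}<1/2$.

We next consider four kinds of clash. In each, $ab$ and $a'b'$ denote edges of this auxiliary graph.
\begin{itemize}
\item $U_a\cap U_{a'}\ne\emptyset$ with $a'\ne a$. This has probability at most $2h^2/(\eta k)$.
\item $\lambda_a(w_b)\in U_a$. Exposing $w_b$ last bounds the probability by $h^2/|A|$.
\item $\lambda_a(w_b)\in U_{a'}$ with $a'\ne a$. Exposing the tail from $w_{a'}$ last gives $2h/(\eta k)$.
\item $\lambda_a(w_b)=\lambda_{a'}(w_{b'})$ with $b\notin\{a,a',b'\}$. Exposing $w_b$ last gives $h/|A|$.
\end{itemize}
There are at most $3M^4\le48\eta^{-8}$ such events, each of probability at most $2h^2/(\eta^2d)$. By \eqref{size}, their total probability is at most $384\eta<1/2$.

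Fix an outcome with no clash and with all out-degrees at least $2$. The last vertex of a longest path has two out-neighbors on that path, so the auxiliary graph has a cycle of length at least $3$. Of any two different edges of this cycle, one has its head outside the other. Hence concatenating the walks $W_a(w_b)$ around the cycle gives a rainbow closed walk in $G$. Its length is at most $Mh\le\ell$, a contradiction.
\end{proof}

\section{Attaching Vertices to the Walk}\label{sec:attach}
\begin{proof}[Proof of Lemma \ref{attach}]
We generate the segment in a particular way. Take independent uniform \emph{priorities} $\xi(i,\tau,c)\in[0,1]$ for $1\le i\le h$, $\tau\in\{0,1\}$ and $c\in P$. In round $i$, pick from the relevant list the color $c$ for which $\xi(i,\tau_i,c)$ is smallest. Write $\omega_i=(\tau_i,\beta_i)$. Once $\xi$ is fixed, each coin sequence $\omega=(\omega_1,\dots,\omega_h)$ determines a segment.

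Put $\rho=\eta/(2h)$. Call a segment \emph{tame} if it is not void and the winning priority in every round is at most $\rho$. Every list has at least $k$ colors and $(1-\rho)^k\le1/(\rho k)$. So by \eqref{size},
\begin{equation}\label{tame}
\Pr(\text{not tame})\le\frac{h^2}{k}+\frac{2h^2}{\eta k}\le\eta .
\end{equation}
Let $Y(\omega)$ be $X_h$ if the segment is tame, and a special symbol otherwise. Call round $i$ \emph{decisive} if there is no coin sequence $\omega'$ that agrees with $\omega$ before round $i$ and has $\omega'_i=(1,0)$ and $Y(\omega')=Y(\omega)$.

\begin{claim}
For each fixed $\xi$, the expected number of decisive rounds is at most $2\eta h$.
\end{claim}

\textit{Proof of the claim.} The variable $Y$ takes at most $\Lambda+1$ values. The chain rule for mutual information gives
\[
\sum_{i=1}^hI(\omega_i;Y\mid\omega_1,\dots,\omega_{i-1})=H(Y)\le\log(\Lambda+1).
\]
The $i$th term is the expected relative entropy of the law of $\omega_i$ given $(Y,\omega_1,\dots,\omega_{i-1})$ with respect to its unconditional law. These conditioning variables determine whether round $i$ is decisive. If it is, the conditional law gives no mass to the value $(1,0)$, whose unconditional probability is $p=\eta(1-\eta)$. The relative entropy is then at least $\log\frac1{1-p}\ge\eta/2$. So the expected number of decisive rounds is at most $2\eta^{-1}\log(\Lambda+1)\le2\eta h$. This proves the claim.

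\medskip

Fix $i$. Let $w^*=X_{i-1}b$, where $b\in C(X_{i-1})\cap P$ minimizes $\xi(i,1,b)$. Let $O$ be the set of colors $c\in P\setminus U$ such that $\xi(j,\tau,c)\le\rho$ for some $j>i$ and some $\tau$.

Suppose that the segment is tame and round $i$ is not decisive. The segment determined by the corresponding $\omega'$ is then also tame. It moves to $w^*$ in round $i$ and ends at $X_h$. Its later rounds give a rainbow walk of length less than $h$ from $w^*$ to $X_h$, with colors in $U\cup O$.

Now condition on a record with $\tau_i=0$. This tells us only that, in each round $j$, the color $c_j$ had the smallest value of $\xi(j,\tau_j,\cdot)$ in a known list. In particular $\xi(i,1,\cdot)$ is unaffected, so $w^*$ is uniform on $N_P(X_{i-1})$ and independent of $O$. If we also condition on the winning priorities, the other priorities are independent, and each is uniform on an interval of the form $[x,1]$. Thus the colors of $P\setminus U$ enter $O$ independently, each with probability at most $2h\rho=\eta$. It follows that, given the record, $O$ is stochastically dominated by $Q$.

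Being attached is an increasing property of $Q$. So, given the record, the expected number of vertices of $N_P(X_{i-1})$ that are not attached is at most
\[
d\cdot\Pr(\text{the segment is not tame or round $i$ is decisive}\mid\text{record}).
\]
Average over records and sum over $i$. By \eqref{tame} and the claim, the total is at most $d(\eta h+2\eta h)$.
\end{proof}

\section{Proofs of Theorems \ref{group}, \ref{main} and \ref{efx}}\label{proofs}
\subsection{Proof of Theorem \ref{key}}
\emph{Mark} each color independently with probability $\eta$. Put $t=\lfloor(1-\eta)\ell/h\rfloor$ and $r=th$. Since $h\le\eta\ell$, we have $(1-2\eta)\ell\le r\le(1-\eta)\ell$. We build a walk $W$ from $v$ in $t$ stages, starting with the set $P_1$ of all colors.

At stage $s$, the set $P_s$ omits at most $(s-1)h\le(1-\eta)d$ colors, so it is a pool. Using the strategy from Lemma \ref{short}, run a segment from the current end of $W$. If $c_i$ is being picked for the first time, we let $\beta_i=1$ exactly when $c_i$ is marked. Otherwise we toss a fresh coin for $\beta_i$. Let $U_s$ be the set of picked colors and put $P_{s+1}=P_s\setminus U_s$. If the segment is not void, append its moves to $W$. If it is void, leave $W$ unchanged.

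The walk $W$ is rainbow and uses only unmarked colors. A mark is not inspected until its color is picked. Hence each segment has the correct distribution, and given the records of stages $1,\dots,s$, the marks on $P_{s+1}$ are still independent with probability $\eta$. Moreover, appending a rainbow walk of length at most $h$ with colors in $P_s$ to the first $s-1$ stages of $W$ leads to a vertex of $\Reach_\ell(v)$. So Lemma \ref{attach} applies at stage $s$, with $Q$ the set of marked colors in $P_{s+1}$.

\medskip

Give round $i$ of stage $s$ the number $j=(s-1)h+i$. Let $u_j$ be the vertex $X_{i-1}$ of that stage, and let $F_j=U_1\cup\dots\cup U_s$. Then \textbf{A1} holds. Call a pair $(j,c)$ with $c\in C(u_j)\setminus F_j$ \emph{good} if, in the notation of its stage,
\begin{enumerate}
\item[\textbf{B1}] the segment is not void and $\tau_i=\beta_i=0$;
\item[\textbf{B2}] $c$ is not marked;
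\item[\textbf{B3}] $u_jc$ is not an out-neighbor of any of $X_i,\dots,X_{h-1}$;
\item[\textbf{B4}] $u_jc$ is attached.
\end{enumerate}
In each stage, the expected number of pairs failing \textbf{B1} is at most $3\eta dh$, and for \textbf{B2} it is at most $\eta dh$. Among pairs satisfying \textbf{B1}, Lemmas \ref{short} and \ref{attach} give the bound $3\eta dh$ for each of \textbf{B3} and \textbf{B4}. We may therefore fix an outcome in which at most $10\eta\ell d$ pairs are not good.

For a good pair, $u_j$ lies on $W$ and the color $c$ has not been used by then, so $u_jc\in\Reach_\ell(v)$. Suppose that two different good pairs $(j,c)$ and $(j',c')$ give the same vertex $w$. Since $G$ has no parallel edges, we may assume $j<j'$. By \textbf{B3}, the two pairs belong to different stages $s<s'$.

By \textbf{B4} there is a rainbow walk of length less than $h$ from $w$ to the end of segment $s$, each of whose colors is marked or lies in $U_s$. Continue along $W$ to $u_{j'}$, and return to $w$ by the edge of color $c'$. The colors on this part of $W$ are unmarked and lie in $U_{s+1}\cup\dots\cup U_{s'}$. The color $c'$ is unmarked and lies outside $U_1\cup\dots\cup U_{s'}$. We have found a rainbow closed walk of length at most $th\le\ell$, a contradiction. This proves \textbf{A2}. \qed

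\subsection{Proof of Theorems \ref{main} and \ref{group}}
Counting the pairs in \textbf{A2} shows that, under the hypotheses of Theorem \ref{key},
\begin{equation}\label{count}
|\Reach_\ell(v)|\ge\sum_{j=1}^r(d-j-\eta\ell)-10\eta\ell d\ge\ell d-\ell^2/2-14\eta\ell d .
\end{equation}
In Theorem \ref{main} we may assume that $G$ is $d$-tidy and that $n\le\ell d$. By taking $C_0$ large we may also assume that $\ell$ is large. Put $\eta=\ell^{-1/16}$. If $d\le\ell^3$, then Theorem \ref{key} applies with $\Lambda=\ell^4$, and \eqref{count} gives the result.

If $d>\ell^3$, keep each vertex independently with probability $p=\ell^3/d$, and note that $\ell^3\le pn\le\ell^4$. By the Chernoff bound, the expected number of kept vertices with fewer than $d'=\ell^3-\ell^2$ kept out-neighbors is at most $\ell^4e^{-\ell/2}$. The number $n'$ of kept vertices is within $pn/\ell$ of $pn$ with probability at least $1-2e^{-\ell/3}$. So some outcome is a nonempty graph with minimum color out-degree at least $d'$ and $n'\le(1+1/\ell)pn$. The previous case gives $n'\ge(1-15\eta)\ell^4$, and hence $n\ge(1-16\eta)\ell d$.

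The last sentence of Theorem \ref{main} is the case $\ell=d$. For Theorem \ref{group}, apply Theorem \ref{main} to $\Cay(\Gamma,S)$ and read off the colors of the resulting cycle. \qed

\subsection{Proof of Theorem \ref{efx}}
Take a graph as in the definition of $R(s)$ with $q$ parts. We may assume that $q$ is large and $q>s$. Reverse all edges, keep one edge from each vertex to each other part, and color every edge by the part containing its head. The result is $d$-tidy with $d=q-1$ and has no rainbow cycle. Apply Theorem \ref{key} with $\ell=d$, $\Lambda=q^2$ and $\eta=d^{-1/16}$.

Let $j_0=\lfloor(1-\sqrt\eta)d\rfloor\le r$, and let $B$ be the set of colors outside $F_{j_0}$. By \textbf{A1}, $|B|\ge\sqrt\eta\,d/2$. Every $C(u_j)$ omits just one color, so there are at least $j_0(|B|-1)$ pairs $(j,c)$ with $j\le j_0$ and $c\in B\cap C(u_j)$. The corresponding vertices $u_jc$ lie in the parts indexed by $B$. By \textbf{A2},
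\[
s|B|\ge j_0(|B|-1)-10\eta d^2 .
\]
Thus $s\ge(1-24\sqrt\eta)d$, which gives $q\le s+O(s^{31/32})$. \qed

\section{The Uncolored Case}\label{sec:ch}
Fix $1/m\ll1/K\ll\delta\ll1$. Throughout this section, $G$ is a directed graph on $n$ vertices in which every out-degree equals $d\ge1$ and no cycle has length at most $m$. We prove that $n>(m-1)d$. Theorem \ref{ch} follows by deleting surplus edges and taking $m=\lceil n/d\rceil+1$.

The plan is to show that every ball of radius $j\le 0.56m$ has about $j(d-d/m)$ vertices or more. By a standard averaging over in-balls and out-balls, this gives $n\ge(m-1-o(1))d$. We then show that if this estimate is nearly tight, many balls are noticeably larger.

We use Shen's theorem \cite{Sh2} that a directed graph on $N$ vertices with minimum out-degree $d'\ge1$ has a cycle of length at most $N/d'+73$. It implies the first of the following two facts, and the second is immediate by counting.
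\begin{enumerate}
\item[\textbf{C1}] If a directed graph has no cycle of length at most $g>73$, then every nonempty vertex set $A$ contains a vertex with at most $|A|/(g-73)$ out-neighbors in $A$.
\item[\textbf{C2}] If a relation on a finite set contains more than half of all ordered pairs, then two elements, possibly equal, are related in both directions.
\end{enumerate}

For a nonempty \emph{root set} $A$, let the \emph{layer} $L_t$ consist of the vertices at distance exactly $t$ from $A$. Put $B_t=L_0\cup\dots\cup L_t$ and $B_{-1}=\emptyset$. A vertex of $L_t$ is \emph{forward} if the distance from it to $B_{t-1}$ exceeds $K$. The idea of rerouting the edges that leave the last layer of a ball, used in the next lemma, comes from Chv\'atal and Szemer\'edi \cite{CS}.

\begin{lemma}\label{forward}
Suppose that $|B_t|\le0.7md$ and $|L_t|\le3d$.
\begin{enumerate}
\item[\textbf{D1}] There is a vertex of $L_t$ whose distance to $B_{t-1}$ exceeds $3K$.
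\item[\textbf{D2}] Every forward vertex of $L_t$ reaches at least $(1-4/K)d$ vertices of $L_{t+1}$ within $K$ steps. In particular, $|L_{t+1}|\ge(1-4/K)d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that \textbf{D1} fails. For $u\in L_t$, choose $\phi(u)\in B_{t-1}$ within distance $3K$ from $u$. For $u\in B_{t-1}$, put $\phi(u)=u$. Let $G'$ be the directed graph on $B_t$ in which $u$ has out-neighborhood $N^+(\phi(u))$. An edge of $G'$ represents a walk in $G$ of length at most $3K+1$, and represents a single edge unless its tail is in $L_t$. So $G'$ has no closed walk of length between $1$ and $m/(3K+1)$.

Put $T=\lceil\sqrt m\rceil$. Fix $x\in B_t$, and let $V_x$ be the set of vertices of $B_t$ within distance $T$ from $x$ in $G$. We claim that $|V_x|>0.9Td$. If not, then repeated use of \textbf{C1} orders $V_x$ so that each vertex has at most $0.01d$ out-neighbors in $G'$ that precede it.

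Walk from $x$ in $G'$ as follows. Provided that all out-neighbors of the current vertex lie in $V_x$, at least $0.99d$ of them come after it. Look at the last $\lceil0.05d\rceil$ of these. Move to one outside $L_t$ if possible, and to the very last one otherwise. Each step advances at least $0.94d$ places in the order. A step that ends in $L_t$ advances over at least $0.05d$ vertices of $L_t$, so there are at most $60$ such steps. At most $61$ steps therefore start in $L_t$, and the proviso holds for the first $T-183K$ steps. This gives $|V_x|\ge0.94d(T-183K)>0.9Td$, proving the claim.

Now join each $x\in B_t$ to all other vertices of $V_x$. The resulting graph has minimum out-degree at least $0.8Td$. By Shen's theorem it has a cycle of length at most $0.7m/(0.8T)+73$. This yields a closed walk in $G$ of length at most $0.875m+73T\le m$, a contradiction.

For \textbf{D2}, let $u\in L_t$ be forward, and let $Y_i$ be the set of vertices reached from $u$ by walks of length at most $i$ inside $L_t$. For some $i<K$ we have $|Y_{i+1}\setminus Y_i|\le3d/K$. By \textbf{C1}, some $y\in Y_i$ has at most $d/K$ out-neighbors in $Y_i$. It has none in $B_{t-1}$, so it has at least $(1-4/K)d$ in $L_{t+1}$.
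\end{proof}

A layer with more than $3d$ vertices is large enough to pay for itself and for the next layer. So \textbf{D2} has the following consequence, valid in every graph satisfying the standing assumptions of this section.
\begin{enumerate}
\item[\textbf{D3}] For $i\le0.7m$, at least $(1-\delta)id$ vertices lie within distance $i$ from any given vertex.
\end{enumerate}

We need a much finer bound than \textbf{D2} for most layers. Call a layer \emph{wide} if it has more than $(1+\delta)d$ vertices. Call $t\ge3$ \emph{clean} if $|B_t|\le0.6md$ and none of $L_{t-3},\dots,L_t$ is wide. Put
\[
f_t=d-|L_{t+1}|,\qquad\Delta=(1+50\sqrt\delta)\,d/m .
\]
Let $Z_t$ be the set of $z\in L_t$ such that all but at most $\sqrt\delta\,d$ vertices of $L_{t-1}$ reach $z$ within $K$ steps.

\begin{lemma}\label{clean}
Let $t$ be clean.
\begin{enumerate}
\item[\textbf{E1}] $|L_t\setminus Z_t|\le9\sqrt\delta\,d$, and $|Z_t|\ge0.9d$.
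\item[\textbf{E2}] At most $3\sqrt\delta\,d$ vertices of $L_{t-2}\cup L_{t-1}$ lie within distance $0.46m$ from $Z_t$.
\item[\textbf{E3}] No vertex of $B_{t-3}$ lies within distance $0.3m$ from $Z_t$.
\item[\textbf{E4}] There is a set $Y$ with $Z_t\subseteq Y\subseteq B_t$ and $|Y\setminus L_t|\le3\sqrt\delta\,d$ such that $G[Y]$ has minimum out-degree at least $f_t-41\sqrt\delta\,d/m$.
\item[\textbf{E5}] $f_t\le\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t-3\le a\le t-1$. By \textbf{D2}, we have $|L_{a+1}|\ge(1-\delta)d$, and each forward vertex of $L_a$ reaches all but at most $2\delta d$ vertices of $L_{a+1}$ within $K$ steps.

We first show that at most $6\delta d$ vertices of $L_{a+1}$ fail to be forward. Suppose otherwise, and take $u\in L_a$ as in \textbf{D1}. Let $J$ be the set of non-forward vertices of $L_{a+1}$ within distance $K$ from $u$, so that $|J|>4\delta d$. Each $x\in J$ reaches some vertex of $B_a$ within $K$ steps. That vertex is within distance $2K$ from $u$, so it lies in $L_a$ and is forward. Hence $x$ reaches more than half of $J$ by walks of length between $1$ and $2K$. Now \textbf{C2} gives a closed walk of length at most $4K$, a contradiction.

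It follows that there are at most $9\delta d^2$ pairs $(x,z)\in L_{t-1}\times L_t$ for which $x$ does not reach $z$ within $K$ steps. This gives \textbf{E1}. Note also that every forward vertex of $L_{t-2}$ reaches \emph{every} vertex of $Z_t$ within $2K$ steps, by way of $L_{t-1}$.

For \textbf{E2}, the last observation shows that no forward vertex of $L_{t-2}$ is within distance $0.46m$ from $Z_t$. This leaves at most $6\delta d$ vertices of $L_{t-2}$. Let $J'$ be the set of $x\in L_{t-1}$ that lie within distance $0.46m$ from some $z(x)\in Z_t$, and suppose that $|J'|>2\sqrt\delta\,d$. For each $x'\in J'$, more than half of the vertices of $J'$ reach $z(x')$ within $K$ steps. By \textbf{C2}, there is a closed walk of length at most $2(0.46m+K)\le m$, a contradiction.

For \textbf{E3}, let $x\in B_{t-3}$, and let $D$ be the set of non-forward vertices of $L_{t-2}$. Apply \textbf{D3} to a spanning subgraph of $G-D$ with all out-degrees equal to $d-|D|\ge(1-6\delta)d$. It shows that $x$ reaches more than $0.6md\ge|B_{t-3}|$ vertices within $0.65m$ steps while avoiding $D$. The first vertex outside $B_{t-3}$ on such a walk is a forward vertex of $L_{t-2}$. So $x$ reaches every vertex of $Z_t$ within $0.65m+2K$ steps. Since $G$ has no closed walk of length at most $m$, \textbf{E3} follows.

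For \textbf{E4}, let $Y_i$ be the set of vertices reached from $Z_t$ by walks of length at most $i$ inside $B_t$. For $i\le0.3m$, the first three parts give $|Y_i\setminus L_t|\le3\sqrt\delta\,d$ and $|Y_i\setminus Z_t|\le12\sqrt\delta\,d$. So for some $i<\lfloor0.3m\rfloor$ we have $|Y_{i+1}\setminus Y_i|\le41\sqrt\delta\,d/m$. All out-neighbors of $Y_i$ lie in $Y_{i+1}\cup L_{t+1}$, so we may take $Y=Y_i$. Finally $|Y|\le(1+4\sqrt\delta)d$, and applying \textbf{C1} to $Y$ gives \textbf{E5}.
\end{proof}

\begin{lemma}\label{volume}
Suppose that $1\le|A|\le d$ and $j\le0.56m$. Then
\begin{equation}\label{vol}
|B_j|-|A|\ge j(d-\Delta)-\delta d .
\end{equation}
If moreover $|B_j|\le0.6md$ and exactly $w$ of the layers $L_1,\dots,L_j$ are wide, then
\begin{equation}\label{fine}
|B_j|-|A|\ge jd-\delta d+\frac{w\delta d}2-\sum_{t<j,\ t\text{ clean}}\max(f_t,0).
\end{equation}
\end{lemma}

\begin{proof}
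If $|B_j|>0.6md$ then \eqref{vol} is clear. Otherwise it follows from \eqref{fine} and \textbf{E5}.

To prove \eqref{fine}, write $|B_j|-|A|=jd-\sum_{t<j}f_t$. By \textbf{D2}, we have $f_t\le4d/K$ when $|L_t|\le3d$, and in any case $f_t\le d$. Consider an index $t<j$ that is not clean and has $f_t>0$. If there is a wide layer $L_i$ with $t-3\le i\le t$, charge $f_t$ to the latest one. Note that $i\ge1$, since $L_0$ is not wide. If there is no such layer then $t\le2$, and these indices contribute at most $12d/K\le\delta d$ in total.

A wide layer $L_i$ contributes $-f_{i-1}=|L_i|-d$ to the count. If $|L_i|\le3d$, this contribution exceeds $\delta d$ and the layer is charged at most $16d/K$. Otherwise the contribution exceeds $2d$ and the charge is at most $d+12d/K$. In both cases at least $\delta d/2$ remains.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ch}]
Suppose that $n\le(m-1)d$. Replacing each vertex by $m$ twins changes neither $n/d$ nor the length of a shortest cycle, so we may assume $d\ge m$. Put $j=\lfloor0.45m\rfloor$ and $j'=m-j$. Let $b_i(x)$ be the number of vertices other than $x$ within distance $i$ from $x$. If $x\ne y$, we cannot have both $y$ within distance $j$ from $x$ and $x$ within distance $j'$ from $y$. Therefore
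\begin{equation}\label{avg}
\frac1n\sum_x\bigl(b_j(x)+b_{j'}(x)\bigr)\le n-1<(m-1)d .
\end{equation}
In particular, there are a vertex $x$ and an $i\in\{j,j'\}$ with $b_i(x)<i(d-d/m)$. From now on the layers are those of the root set $\{x\}$. By \eqref{fine},
\[
\sum_{t<i,\ t\text{ clean}}\max(f_t,0)>\frac{id}m-\delta d+\frac{w\delta d}2 ,
\]
and each term on the left is at most $\Delta$. It follows that $w\le3/\delta$, and that at least $0.3m$ clean indices $t<i$ have $f_t\ge0.9d/m$. Hence there are at least $0.2m$ indices $t$ such that $f_t\ge0.9d/m$ and $t$, $t+1$, $t+2$ are all clean.

\begin{claim}
For each such $t$, at least $0.05d$ vertices $z\in L_t$ satisfy $b_j(z)\ge j(d-\Delta)+0.1d$.
\end{claim}

\textit{Proof of the claim.} For any clean $a$ and any nonempty $W\subseteq Z_a$, some vertex of $W$ has at least
\begin{equation}\label{late}
d-|L_a\setminus W|-4\sqrt\delta\,d
\end{equation}
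out-neighbors in $L_{a+1}$. Indeed, \textbf{C1} gives a vertex with at most $\sqrt\delta\,d$ out-neighbors in $W$, and by \textbf{E2} and \textbf{E3} it has at most $3\sqrt\delta\,d$ out-neighbors in $B_{a-1}$.

Let $Z'$ be the set of vertices of $Z_t$ with at least $0.9d$ out-neighbors in $L_{t+1}$. Then $|Z'|\ge0.05d$, since otherwise \textbf{E1} and \eqref{late} with $W=Z_t\setminus Z'$ give a contradiction. Fix $z\in Z'$. Applying \textbf{E1} and \eqref{late} with $a=t+1$ and $W=N^+(z)\cap Z_{t+1}$, we find an out-neighbor $z'$ of $z$ with at least $0.89d$ out-neighbors in $L_{t+2}$. Put $A'=N^+(z')\cap Z_{t+2}$, so that $0.88d\le|A'|\le d$. The following three sets lie within distance $j$ from $z$.
\begin{itemize}
\item The vertices of $L_t$ reached from $z$ within $j$ steps in $G[Y]$, where $Y$ is given by \textbf{E4}. This graph has minimum out-degree at least $0.8d/m$. By \textbf{D3}, applied to a spanning subgraph with equal out-degrees, there are at least $(1-\delta)0.8jd/m-3\sqrt\delta\,d\ge0.34d$ such vertices.
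\item The set $N^+(z)\cap L_{t+1}$, which has at least $0.9d$ vertices.
\item The vertices outside $L_t\cup L_{t+1}$ that lie within distance $j-2$ from $A'$. By \eqref{vol} for the root set $A'$ and \textbf{E2} for the index $t+2$, there are at least $0.88d+(j-2)(d-\Delta)-4\sqrt\delta\,d$ of them.
\end{itemize}
These sets are disjoint, and their sizes add up to at least $j(d-\Delta)+0.11d$. This proves the claim.

\medskip

Different indices $t$ give disjoint layers, so the claim supplies at least $0.01md\ge0.01n$ vertices. For every other term in \eqref{avg} we use \eqref{vol}. The left side of \eqref{avg} is then at least
\[
m(d-\Delta)-2\delta d+0.001d=(m-1)d+(0.001-50\sqrt\delta-2\delta)d>(m-1)d ,
\]
a contradiction.
\end{proof}

\section{Concluding Remarks}
Inequality \eqref{count} holds at every vertex. Taking $\ell=d$ and $\Lambda=d^2$ shows that in a graph of minimum color out-degree $d$ with no rainbow cycle, every vertex reaches at least $d^2/2-O(d^{31/16})$ vertices by rainbow paths. In a Cayley graph this bounds the number of products of distinct elements of $S$, a quantity studied for abelian groups by Eggleton and Erd\H os \cite{EE}. We have not tried to optimize the exponents. The exact form of Theorem \ref{main}, and the question whether $R(s)=s$, are not settled here.

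\medskip

Theorem \ref{ch} does not prove the Caccetta--H\"aggkvist conjecture, and it says nothing about small values of $n/d$. The loss of about $d/m$ per layer in \textbf{E5} really occurs. Arrange $m+1$ copies of $\Cay(\Z_{mk+1},\{1,\dots,k\})$ in a cycle, and add all edges from each copy to the next. This graph has $d=(m+1)k+1$, has $n=md+1$, and has no cycle of length at most $m$. If one copy is the root set, every layer has only $d-k$ vertices. The last step of our proof recovers a fixed fraction of this loss from the cycles inside the layers. To remove the remaining $+1$ by this method, one would have to recover all of it.

\end{document}
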